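\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\s}{\sigma}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sig}{\Sigma_T}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Cov}{Cov}

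\begin{document}

\title{Finitary Isomorphism for Subadditive Equilibrium States}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every $\psi$-mixing process on a finite alphabet is finitarily isomorphic to a Bernoulli shift. We also prove that a totally ergodic equilibrium state of a quasi-multiplicative subadditive potential with bounded distortion is $\psi$-mixing. These equilibrium states, which Call and Park showed to be $K$ and later Bernoulli, are therefore classified by their entropy up to finitary isomorphism.
\end{abstract}

\maketitle

\section{Introduction}

An equilibrium state of a continuous function $\vp$ over a dynamical system $f$ is an invariant probability measure that maximizes $h_\mu(f)+\int\vp\,d\mu$. Once such a measure is known to be unique, one asks how closely it resembles a sequence of independent trials. For H\"older functions on a mixing subshift of finite type $(\Sig,\s)$, the classical answer is that it is isomorphic to a Bernoulli shift \cite{Bowen}. Such an isomorphism need only be measurable. A stronger requirement is that it be \textit{finitary}: almost surely, each symbol of either sequence can be computed without error from finitely many symbols of the other. This paper constructs finitary isomorphisms for the equilibrium states of subadditive potentials.

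A sequence $\Phi=\{\log\vp_n\}_{n\in\N}$ of continuous functions on $\Sig$ is \textit{subadditive} if $\vp_{m+n}\le \vp_m\cdot(\vp_n\circ\s^m)$ for all $m,n$. By \cite{CFH}, its pressure satisfies
$$P(\Phi)=\sup_{\mu}\Big\{h_\mu(\s)+\lim_{n\to\infty}\frac1n\int\log\vp_n\,d\mu\Big\},$$
where $\mu$ ranges over the invariant probability measures. The maximizers are the \textit{equilibrium states} of $\Phi$. Let $\cL$ be the set of admissible words, and put $\wt\Phi(\sI)=\sup_{x\in[\sI]}\vp_{|\sI|}(x)$ for $\sI\in\cL$. The potential has \textit{bounded distortion} if $\wt\Phi(\sI)/\vp_{|\sI|}(x)$ is bounded over $\sI\in\cL$ and $x\in[\sI]$. It is \textit{quasi-multiplicative} if there are $c>0$ and $k\in\N$ such that all $\sI,\sJ\in\cL$ admit a word $\sK$ with
\begin{equation}\label{eq:qm}
|\sK|\le k,\qquad \sI\sK\sJ\in\cL,\qquad \wt\Phi(\sI\sK\sJ)\ge c\,\wt\Phi(\sI)\wt\Phi(\sJ).
\end{equation}
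It is \textit{uniformly quasi-multiplicative} if, for some $c$ and $k$, one can always take $|\sK|=k$.

Feng \cite{Feng} showed that a quasi-multiplicative potential with bounded distortion has a unique equilibrium state. Call and Park proved that if this measure is totally ergodic, then it has the $K$-property \cite[Theorem A]{CP1}, and they later proved that it is Bernoulli \cite{CP2}. More is known for potentials that come from matrices. Following work of Piraino \cite{Piraino}, Morris \cite{Morris} proved that totally ergodic generalised matrix equilibrium states are $\psi$-mixing. Uniform quasi-multiplicativity and $\psi$-mixing were obtained for classes of locally constant cocycles by Mohammadpour and Park \cite{MP}, and for $1$-typical fiber-bunched cocycles by Mohammadpour and Varandas \cite{MV}. The recent preprint \cite{Austin} also concerns the Bernoulli property of unique equilibrium measures; its full text was not available to us, and we do not use it.

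Our main result has the hypotheses of \cite[Theorem A]{CP1}.

\begin{thmx}\label{thm:A}
Let $\Phi$ be a quasi-multiplicative subadditive potential on $\Sig$ with bounded distortion, and assume that its equilibrium state $\mu$ is totally ergodic. Then
\begin{enumerate}
\item $\Phi$ is uniformly quasi-multiplicative;
\item $\mu$ is $\psi$-mixing;
\item $(\Sig,\s,\mu)$ is finitarily isomorphic to every Bernoulli shift of entropy $h_\mu(\s)$.
\end{enumerate}
\end{thmx}

All alphabets in this paper are finite. Each of the three conclusions implies total ergodicity, so this hypothesis cannot be weakened. The third conclusion does not follow from the Bernoulli property, or even from the weak Bernoulli property: del Junco and Rahe \cite{dJR} constructed a weak Bernoulli process that is not a finitary factor of any independent process. We deduce it from the following general theorem.

\begin{thmx}\label{thm:B}
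Every $\psi$-mixing stationary process on a finite alphabet is finitarily isomorphic to every Bernoulli shift of the same entropy.
\end{thmx}

This conclusion was proved by Keane and Smorodinsky for Bernoulli shifts and mixing Markov chains \cite{KS1,KS2}, and by Smorodinsky for finitely dependent processes \cite{Smor}. Rudolph gave an abstract characterization of the processes for which it holds \cite{Rud1}, and verified it for mixing Markov chains with exponential return times \cite{Rud2}; see also \cite{Spinka}. Closest to our method is the relative isomorphism theorem of Meyerovitch and Spinka \cite[Theorem 3.3]{MS} for finitarily pro-dependent processes. Each of these classes is defined through some form of exact conditional independence. Theorem \ref{thm:B} assumes only approximate independence, with no rate.

When total ergodicity fails, the conclusions hold after passing to a bounded power of the shift.

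\begin{thmx}\label{thm:C}
Let $\Phi$ be a subadditive potential on $\Sig$ with bounded distortion that satisfies \eqref{eq:qm}. Its equilibrium state is the average of $p\le k+1$ mutually singular $\s^p$-invariant measures, which are cyclically permuted by $\s$. With respect to $\s^p$, each of them is $\psi$-mixing and finitarily isomorphic to a Bernoulli shift.
\end{thmx}

The last theorem applies these results to matrix cocycles; see Subsection \ref{sec:thermo} for the terminology.

\begin{thmx}\label{thm:D}
The following measures are finitarily isomorphic to Bernoulli shifts:
\begin{enumerate}
\item the natural extension of any totally ergodic generalised matrix equilibrium state;
\item the equilibrium state of the singular value potential $\Phi^s_{\mathcal A}$, for any $s\ge0$ and any typical, H\"older continuous, fiber-bunched cocycle $\mathcal A\colon\Sig\to\mathrm{GL}_d(\mathbb R)$.
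\end{enumerate}
\end{thmx}

We obtain no rate of $\psi$-mixing and no bound on the coding length. Section \ref{sec:prelim} fixes notation and collects the results that we quote. Section \ref{sec:general} contains the general arguments, which make no reference to potentials. The main theorems are deduced in Section \ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Base dynamical system}
A \textit{process} $X=(X_t)_{t\in\Z}$ is the coordinate sequence of a shift-invariant probability measure $\mu$ on a two-sided full shift. We write $h(X)$ for its entropy. For $I\subset\Z$, let $\F_I$ be the $\s$-algebra generated by $X_I=(X_t)_{t\in I}$. An event is \textit{local} if it belongs to $\F_I$ for a finite set $I$. The translate of an event $E$ by $t$ is $E_t=\s^{-t}E$. A word placed on an interval is identified with the corresponding cylinder, and juxtaposition of events means intersection.

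We will often meet inequalities whose two sides are finite measures as functions of each event involved. Such an inequality holds for all events once it holds for cylinders. In particular, when it concerns conditional measures, a single null set serves for all events.

\subsection{Mixing properties of invariant measures}
A measure is \textit{totally ergodic} if it is ergodic for every $\s^n$, $n\ge1$. We use the following standard facts \cite{CFS}. The tail $\s$-algebras $\bigcap_n\F_{\ge n}$ and $\bigcap_n\F_{<-n}$ of a process agree modulo null sets and contain the invariant sets. They are trivial exactly when the process has the $K$-property. A $K$-process is mixing, and each of its nontrivial factors is non-atomic and has positive entropy.

If $P$ is any probability measure, invariant or not, for which $\bigcap_n\F_{\ge n}$ is trivial, then reverse martingale convergence gives
\begin{equation}\label{eq:tail}
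\lim_{n\to\infty}\ \sup_{F\in\F_{\ge n}}|\Cov_P(E,F)|=0\qquad\text{for every event }E.
\end{equation}
Here $\Cov_P(E,F)=P(EF)-P(E)P(F)$.

\begin{defn}
A process has \textit{bounded dependence} if there are $g\ge1$ and $K\ge1$ such that
\begin{equation}\label{eq:bd}
K^{-1}\mu(A)\mu(B)\le\mu(AB_g)\le K\mu(A)\mu(B)\qquad(A\in\F_{<0},\ B\in\F_{\ge0}).
\end{equation}
It is \textit{$\psi$-mixing} if for every $K>1$ this holds for some $g$.
\end{defn}

If \eqref{eq:bd} holds for one value of $g$, then it holds for all larger values.

\begin{defn}
A factor map $\chi$ between processes is \textit{finitary} if each set $\{x:\chi(x)_0=b\}$ agrees with an open set up to a null set. A \textit{finitary isomorphism} is an isomorphism $\chi$ such that $\chi$ and $\chi^{-1}$ are both finitary.
\end{defn}

Finitary isomorphism is an equivalence relation.

\begin{prop}[\cite{KS1}]\label{prop:KS}
Bernoulli shifts of equal entropy are finitarily isomorphic.
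\end{prop}

\subsection{Thermodynamic formalism and previously known results}\label{sec:thermo}
Bounded distortion enters only through the following result.

\begin{prop}[{\cite[Theorem 5.5]{Feng}; see also \cite[Section 2]{CP1}}]\label{prop:gibbs}
A quasi-multiplicative subadditive potential $\Phi$ on $\Sig$ with bounded distortion has a unique equilibrium state $\mu$. There is $C_0\ge1$ such that
$$C_0^{-1}\le\frac{\mu([\sI])}{e^{-|\sI|P(\Phi)}\wt\Phi(\sI)}\le C_0\qquad(\sI\in\cL).$$
\end{prop}

A \textit{generalised matrix equilibrium state} is an equilibrium state, on a one-sided full shift, of a potential of the form $\vp_n(x)=\prod_{j=1}^r\|A^{(j)}_{x_0}\cdots A^{(j)}_{x_{n-1}}\|^{\beta_j}$, with invertible real matrices $A^{(j)}_i$ and exponents $\beta_j>0$.

\begin{prop}[{\cite[Theorem 1]{Morris}}]\label{prop:morris}
Every totally ergodic generalised matrix equilibrium state is $\psi$-mixing.
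\end{prop}

Fiber-bunching, typicality and the singular value potentials $\Phi^s_{\mathcal A}$ are defined in \cite[Section 2]{CP1}. We need only the following statement about them.

\begin{prop}[{\cite{Park}; \cite[Sections 2.5 and 4.4]{CP1}}]\label{prop:typical}
Let $\mathcal A\colon\Sig\to\mathrm{GL}_d(\mathbb R)$ be H\"older continuous, fiber-bunched and typical, and let $s\ge0$. Then $\Phi_{\mathcal A}^s$ is subadditive and quasi-multiplicative, it has bounded distortion, and its equilibrium state is totally ergodic.
\end{prop}

\subsection{Three elementary tools}
For probability vectors $P,Q$ on a finite set, the \textit{Hilbert distance} $\Theta(P,Q)$ is the least $\theta\ge0$ such that
$$P(a)Q(b)\le e^\theta P(b)Q(a)\qquad\text{for all }a,b,$$
and it is infinite if the supports differ. It is symmetric and satisfies the triangle inequality, and its closed balls are closed convex sets. It does not increase under conditioning on an event or under push-forward by a map. If $\Theta(P,Q)\le\theta$, then $e^{-\theta}Q\le P\le e^\theta Q$.

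\begin{lem}\label{lem:CS}
Let $P,P'$ be probability measures with $P'\le CP$ on the algebra generated by events $E^1,\dots,E^N$. Then
$$\frac1N\sum_{i}|P'(E^i)-P(E^i)|\le\Big(\frac{C}{N^2}\sum_{i,j}|\Cov_P(E^i,E^j)|\Big)^{1/2}.$$
\end{lem}
\begin{proof}
For suitable signs, the left side is $\int f\,dP'$ with $f=\frac1N\sum_i\pm(\mathbf 1_{E^i}-P(E^i))$. Now use $\int f\,dP'\le(\int f^2dP')^{1/2}\le(C\int f^2dP)^{1/2}$.
\end{proof}

\begin{lem}\label{lem:SMB}
If $X$ is ergodic, then for almost every $x$ we have $-\frac1{a+b}\log\mu(x_{[-a,b)})\to h(X)$ as $\min(a,b)\to\infty$.
\end{lem}
\begin{proof}
We repeat Breiman's proof of the Shannon--McMillan--Breiman theorem. The functions $f_n(x)=-\log\mu(x_0\mid x_{[-n,0)})$ converge almost everywhere to a function $f$ of integral $h(X)$, and $\sup_nf_n$ is integrable. Thus $F_N=\sup_{n\ge N}|f_n-f|$ tends to $0$ in $L^1$. The quantity $-\log\mu(x_{[-a,b)})=\sum_{t=-a}^{b-1}f_{t+a}(\s^tx)$ differs from $\sum_{t=-a}^{b-1}f(\s^tx)$ by at most
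$$\sum_{t=-a}^{b-1}F_N(\s^tx)+\sum_{t=-a}^{-a+N-1}F_0(\s^tx).$$
Apply the ergodic theorem for $\s$ and $\s^{-1}$, which also shows that the last sum is $o(a)$. Then let $N\to\infty$.
\end{proof}

\section{Bounded Dependence and Finitary Isomorphism}\label{sec:general}

We first give a criterion for bounded dependence. We then study a process conditioned on one of its factors. We show that a bound on the dependence across one word of the factor yields almost complete conditional independence across suitable longer words, and that this suffices for a relative isomorphism theorem. Two applications of that theorem lead from a process with bounded dependence to a Bernoulli shift.

\subsection{Gaps of fixed length}
The equilibrium states of Proposition \ref{prop:gibbs} will be seen to satisfy, for some $C\ge1$,
\begin{equation}\label{eq:UL}
\mu(AB)\le C\mu(A)\mu(B),\qquad\sum_{j=0}^k\mu(AB_j)\ge C^{-1}\mu(A)\mu(B)\qquad(A\in\F_{<0},\ B\in\F_{\ge0}).
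\end{equation}

\begin{lem}\label{lem:period}
A process $\mu$ satisfying \eqref{eq:UL} is the average of $p\le k+1$ mutually singular $\s^p$-invariant measures that are cyclically permuted by $\s$. Viewed as a process of blocks of length $p$, each of them has the $K$-property and satisfies \eqref{eq:UL} with new constants. If $\mu$ is totally ergodic, then $p=1$.
\end{lem}
\begin{proof}
Modulo null sets, a tail event lies in both $\F_{<0}$ and $\F_{\ge0}$. The second inequality, applied to an invariant set and its complement, shows that $\mu$ is ergodic. The first gives $\mu(A)\le C\mu(A)^2$ for tail events $A$. Hence the tail has finitely many atoms $\Omega^0,\dots,\Omega^{p-1}$, and $\s$ permutes them cyclically. Taking $A=\Omega^0$ and $B=\Omega^i$ in the second inequality shows that $\{0,\dots,k\}$ meets every residue class modulo $p$. So $p\le k+1$. Each $\Omega^i$ is $\s^p$-invariant, so total ergodicity forces $p=1$.

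The measure $\mu(\cdot\mid\Omega^i)$ has trivial tail. To obtain \eqref{eq:UL} for it, apply \eqref{eq:UL} to $A\Omega^i$ and $B\Omega^i$, and note that the terms with $p\nmid j$ vanish.
\end{proof}

The device of nesting one pair of events inside a distant pair, used here and in the next subsection, comes from Bradley's work on mixing coefficients \cite{Br1,Br2}.

\begin{prop}\label{prop:gap}
A mixing process satisfying \eqref{eq:UL} has bounded dependence.
\end{prop}
\begin{proof}
By a \textit{pair} we mean local events $A\in\F_{<0}$ and $B\in\F_{\ge0}$ of positive measure. Put $q_n(A,B)=\mu(AB_n)/(\mu(A)\mu(B))$. Since $q_n\le C$, it suffices to find $n$ with $\inf q_n>0$. Suppose that $\inf q_n=0$ for every $n\ge0$. We claim that for every $i\ge0$ and $\eta>0$, some pair has $q_j\le\eta$ for all $0\le j\le i$. For $i=k$ this contradicts \eqref{eq:UL}.

The case $i=0$ holds by assumption. Suppose that $q_j(A,B)\le\eta$ for $j<i$, where $A\in\F_{[-r,0)}$ and $B\in\F_{[0,r)}$. For any pair $(A',B')$, we have $\mu(\cdot\mid A')\le C\mu$ on $\F_{\ge0}$ and $\mu(\cdot\mid B')\le C\mu$ on $\F_{<0}$. By Lemma \ref{lem:CS} and mixing, the averages over $s\in[r,n-i-r]$ of
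$$|\mu(A_s\mid A')-\mu(A)|\qquad\text{and}\qquad|\mu(B_{s+i-n}\mid B')-\mu(B)|$$
tend to $0$ as $n\to\infty$, uniformly in $(A',B')$. We may therefore fix $n$ such that every pair $(A',B')$ admits an $s$ in this range for which $A''=AA'_{-s}$ and $B''=BB'_{n-i-s}$ satisfy
$$\mu(A'')\ge\tfrac12\mu(A)\mu(A'),\qquad\mu(B'')\ge\tfrac12\mu(B)\mu(B').$$

Now choose $(A',B')$ with $q_n(A',B')\le\eta\mu(A)\mu(B)$. Since $\mu(A''B''_i)\le\mu(A'B'_n)$, we get $q_i(A'',B'')\le4\eta$. For $j<i$, the three events $A'_{-s}$, $AB_j$ and $B'_{n-i-s+j}$ depend on successive disjoint intervals. Hence
$$\mu(A''B''_j)\le C^2\mu(A')\mu(AB_j)\mu(B'),$$
and $q_j(A'',B'')\le4C^2\eta$. As $\eta$ was arbitrary, the claim follows by induction.
\end{proof}

\subsection{A relative version of Bradley's theorem}
Bradley \cite{Br2} proved that a mixing process with bounded dependence is $\psi$-mixing. We need a conditional version of this fact.

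Let $X$ be an ergodic process with law $\mu$, and let $M_t=\pi(X_t)$ for a map $\pi$ between alphabets. We call $X$ an \textit{extension} of $M$. Let $\rho$ be the law of $M$, and let $\cG_I$ be the $\s$-algebra generated by $M_I$. Write $\mu_m$ for the conditional measure given $M=m$, and $\mu^z$ for the conditional measure given $M_{[0,\infty)}=z$. Put $m^+=m_{[0,\infty)}$. If an $M$-word is placed on $[s,t)$, its \textit{left events} are the members of $\F_{<s}$, and its \textit{right events} are the members of $\F_{\ge t}$.

\begin{defn}
An $M$-word $w_0$ of positive measure is a \textit{junction} if there is $K\ge1$ such that
\begin{equation}\label{eq:junction}
\mu(Lw_0R)\,\mu(L'w_0R')\le K\mu(Lw_0R')\,\mu(L'w_0R)
\end{equation}
for all left events $L,L'$ and right events $R,R'$.

An $M$-word $W$ of positive measure is \textit{$\ep$-screening} if the following holds. Let $I\subset\hat I$ be finite intervals, and let $w$ be an $M$-word on $\hat I$ that contains $W$ on each side of $I$. Then
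$$\Theta\big(\mu(X_I\in\cdot\mid wG),\ \mu(X_I\in\cdot\mid w)\big)\le\ep$$
for every $G\in\F_{\Z\setminus\hat I}$ with $\mu(wG)>0$.
\end{defn}

Both properties pass to every word of positive measure that contains the given word.

\begin{prop}\label{prop:screen}
An ergodic extension with a junction has an $\ep$-screening word for every $\ep>0$.
\end{prop}

For the rest of the subsection, fix a junction $w_0$. The hypothesis is symmetric under reversal of time, so each statement below has a mirror image.

\begin{lem}\label{lem:basic}
\begin{enumerate}
\item If $w$ has positive measure and contains $w_0$, then $\mu(LR\mid w)$ is within a factor $K$ of $\mu(L\mid w)\mu(R\mid w)$, for all left events $L$ and right events $R$ of $w$.
\item Let $w$ be a word on $\hat I$ containing $w_0$ on each side of $I$. If $S\in\F_I$, $G\in\F_{\Z\setminus\hat I}$ and $\mu(wG)>0$, then $\mu(S\mid wG)$ is within a factor $K^2$ of $\mu(S\mid w)$.
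\item For almost every $m$ and almost every $z$, the measures $\mu_m$ and $\mu^z$ satisfy \eqref{eq:tail}.
\item For every local event $E$ and almost every $m$, we have $n^{-2}\sum_{s,t\in[-n,0)}|\Cov_{\mu_m}(E_s,E_t)|\to0$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), apply \eqref{eq:junction} to $w$, taking one left event and one right event to be the whole space. For (2), we may assume that $G=LR$. Applying \eqref{eq:junction} at the left copy of $w_0$ compares $\mu(S\mid LwR)$ with $\mu(S\mid wR)$. Applying it at the right copy compares the latter with $\mu(S\mid w)$.

For (3), let $P$ be $\mu_m$ or $\mu^z$. By (1) and martingale convergence, $P(LR)\ge K^{-1}P(L)P(R)$ whenever $L$ and $R$ are left and right events of an occurrence of $w_0$ in $m$ or $z$. Almost surely there are occurrences arbitrarily far to the right. So if $R\in\bigcap_n\F_{\ge n}$, the inequality holds for all local $L$, and hence for $L=R^c$. Thus $P(R)\in\{0,1\}$.

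For (4), let $E\in\F_{[-r,r]}$ and $\gamma_l(m)=\sup_{F\in\F_{\ge l}}|\Cov_{\mu_m}(E,F)|$. If $t-s\ge l+r$, then $|\Cov_{\mu_m}(E_s,E_t)|\le\gamma_l(\s^sm)$. By the ergodic theorem, the upper limit in (4) is at most $2\int\gamma_l\,d\rho$. This tends to $0$ as $l\to\infty$, by (3).
\end{proof}

For a word $w$ of positive measure placed on $[-|w|,0)$, let $D(w)$ be the least $D\ge0$ such that, for almost every $z$,
\begin{equation}\label{eq:D}
\mu^z(LwR)\,\mu^z(L'wR')\le e^D\mu^z(LwR')\,\mu^z(L'wR)
\end{equation}
for all left events $L,L'$ and right events $R,R'$. Set $D(w)=\infty$ if there is no such $D$. Intersecting $R$ and $R'$ in \eqref{eq:junction} with $z_{[0,N)}$ and letting $N\to\infty$ shows that
$$d_0:=D(w_0)\le\log K.$$
Our aim is to show that $\inf_wD(w)=0$.

Almost every $z$ has the following two properties, and we call such $z$ \textit{good}.
\begin{itemize}
\item[(G1)] If $D(w)<\infty$ and $w$ is placed on $[t-|w|,t)$ with $t\le0$, then \eqref{eq:D} holds with $D=D(w)$ for this copy of $w$, provided that $R$ and $R'$ are contained in a common $M$-word $v$ on $[t,0)$.
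\item[(G2)] If $w$ is placed on $[-|w|,0)$ and contains $w_0$ on each side of $I$, then $\mu^z(\cdot\mid LwR)\le K^2\mu(\cdot\mid w)$ on $\F_I$, for all left and right events with $\mu^z(LwR)>0$.
\end{itemize}
Indeed, (G1) holds because $\mu^z(\cdot\mid v)$ is a translate of $\mu^{vz}$. Property (G2) follows from Lemma \ref{lem:basic}(2) and martingale convergence.

Given $\eta>0$, we select nearly extremal events for $w_0$, placed on $[-|w_0|,0)$. Inequality \eqref{eq:D} for $w_0$ with $D=d_0-\eta$ fails on a set of $z$ of positive measure, for some local left events $L^0,L^1$ and local right events $R^0,R^1$. Since $d_0<\infty$, all four terms are positive almost everywhere on this set. Put
$$A^i=L^0w_0R^i,\qquad B^i=L^1w_0R^i\qquad(i=0,1).$$
Then there are real numbers $\alpha,\beta$ and a set $Z$ of positive measure such that
\begin{equation}\label{eq:extremal}
\alpha-\beta>d_0-\eta,\qquad\mu^z(A^0)>e^\alpha\mu^z(A^1),\qquad\mu^z(B^0)<e^\beta\mu^z(B^1)\qquad(z\in Z).
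\end{equation}

These events use up almost all of the dependence permitted across $w_0$. The next lemma shows that little remains for a long word containing many copies of them, provided that the last inequality in \eqref{eq:extremal} survives conditioning on the far right.

\begin{lem}\label{lem:nest}
Let $Z'\subset Z$ have positive measure. For almost every $m$ there is $n_0$ such that the following holds for $n\ge n_0$. Put $w=m_{[-n,0)}$ and
$$T_n=\{t\in[-2n/3,-n/3]:\ (\s^tm)^+\in Z'\text{ and }m_{[t-|w_0|,t)}=w_0\}.$$
Let $z$ be good, let $R,R'\in\F_{\ge0}$, and suppose that some left event $H$ of $w_0$ satisfies
\begin{equation}\label{eq:stable}
\mu^z\big((HB^0)_t\,m_{[t,0)}\,S\big)<e^\beta\mu^z\big((HB^1)_t\,m_{[t,0)}\,S\big)\qquad(t\in T_n,\ S\in\{R,R'\}).
\end{equation}
Then \eqref{eq:D} holds with $D=2\eta$ for these $w,z,R,R'$ and all $L,L'\in\F_{<-n}$.
\end{lem}
\begin{proof}
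The measure $\mu^z$ is an average of the measures $\mu_m$ with $m^+=z$. So by \eqref{eq:extremal} there is $\xi>0$ such that
$$\Gamma=\{m:\ m^+\in Z',\ \ \mu_m(A^0)-\xi>e^\alpha(\mu_m(A^1)+\xi)\}$$
has positive measure. Fix a typical $m$. The proportion of $t\in[-2n/3,-n/3]$ with $\s^tm\in\Gamma$ tends to $\rho(\Gamma)$, and these $t$ belong to $T_n$ because $A^0\subset w_0$. Put $I=[-3n/4,-n/4]$. For large $n$, the word $w$ contains $w_0$ on each side of $I$, and $A^i_t\in\F_I$ for all $t\in[-2n/3,-n/3]$.

We may assume that the left side of \eqref{eq:D} is positive. By (G1) at a copy of $w_0$, all four events $LwR$, $LwR'$, $L'wR$, $L'wR'$ then have positive $\mu^z$-measure. Let $P'$ be $\mu^z$ conditioned on one of them. By (G2), Lemma \ref{lem:basic}(2) and martingale convergence,
$$P'\le K^2\mu(\cdot\mid w)\le K^4\mu_m\qquad\text{on }\F_I.$$
By Lemmas \ref{lem:CS} and \ref{lem:basic}(4), the average of $|P'(A^i_t)-\mu_m(A^i_t)|$ over $t\in[-2n/3,-n/3]$ tends to $0$, uniformly in $z,L,L',R,R'$. Hence, for $n\ge n_0(m)$, there is $t\in T_n$ with $\s^tm\in\Gamma$ and
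\begin{equation}\label{eq:close}
|P'(A^i_t)-\mu_{\s^tm}(A^i)|<\xi\qquad\text{for $i=0,1$ and all four choices of $P'$.}
\end{equation}

Write $v=m_{[t,0)}$. Apply (G1) to the copy of $w_0$ on $[t-|w_0|,t)$, with the left events $L\,m_{[-n,t-|w_0|)}L^0_t$ and $(HL^1)_t$ and the right events $R^0_tvR$ and $R^1_tvR'$. Then do the same with $(L,R,R')$ replaced by $(L',R',R)$. This gives
\begin{align*}
\mu^z(A^0_tLwR)\,\mu^z((HB^1)_tvR')&\le e^{d_0}\mu^z(A^1_tLwR')\,\mu^z((HB^0)_tvR),\\
\mu^z(A^0_tL'wR')\,\mu^z((HB^1)_tvR)&\le e^{d_0}\mu^z(A^1_tL'wR)\,\mu^z((HB^0)_tvR').
\end{align*}
Multiply these inequalities and use \eqref{eq:stable}. The factors involving $B^1$ are positive and cancel, leaving
$$\mu^z(A^0_tLwR)\,\mu^z(A^0_tL'wR')\le e^{2(d_0+\beta)}\mu^z(A^1_tLwR')\,\mu^z(A^1_tL'wR).$$
By \eqref{eq:close} and the definition of $\Gamma$, this implies \eqref{eq:D} with $D=2(d_0+\beta-\alpha)<2\eta$.
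\end{proof}

We use Lemma \ref{lem:nest} twice. In the first application, the future of $M$ is held fixed.

\begin{lem}\label{lem:oneside}
For every local event $F$ and almost every $m$,
$$\lim_{n\to\infty}\ \sup_L\left|\frac{\mu(FL\mid\cG_{\ge-n})(m)}{\mu(L\mid\cG_{\ge-n})(m)}-\mu_m(F)\right|=0,$$
where $L$ ranges over the members of $\F_{<-n}$ for which the denominator is positive.
\end{lem}
\begin{proof}
By translation, we may assume that $F\in\F_{\ge0}$. Fix $\eta>0$ and choose the data in \eqref{eq:extremal}. By Lemma \ref{lem:basic}(3), there are $l$ and a set $Z'\subset Z$ of positive measure such that
$$\mu^z(B^0F')<e^\beta\mu^z(B^1F')\qquad\text{whenever }z\in Z',\ F'\in\F_{\ge l},\ \mu^z(F')\ge\tfrac13.$$
Let $m$ be typical. Replacing $F$ by its complement if necessary, assume that $\mu_m(F)\ge\frac12$. The measure $\mu^{m^+}(\cdot\mid m_{[t,0)})$ is a translate of $\mu^{(\s^tm)^+}$, and its value on $F$ tends to $\mu_m(F)$ as $t\to-\infty$. Therefore \eqref{eq:stable} holds for large $n$ with $z=m^+$, $R=F$, and both $R'$ and $H$ equal to the whole space.

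Apply Lemma \ref{lem:nest}, taking either one of the left events to be the whole space. It shows that $\mu^{m^+}(F\mid L\,m_{[-n,0)})$, which is the quotient in the statement, is within a factor $e^{2\eta}$ of $\mu^{m^+}(F\mid m_{[-n,0)})$ for all $L$. Let $n\to\infty$, and then let $\eta\to0$ along a sequence.
\end{proof}

In the second application, the mirror image of Lemma \ref{lem:oneside} supplies \eqref{eq:stable} for almost all futures at once.

\begin{lem}\label{lem:D}
For every $\eta>0$, there is an $M$-word $w$ of positive measure with $D(w)\le2\eta$.
\end{lem}
\begin{proof}
Choose the data in \eqref{eq:extremal}. The set $\Gamma^*=\{m:m^+\in Z,\ \mu_m(B^0)<e^\beta\mu_m(B^1)\}$ has positive measure and is contained in $w_0$ up to a null set. Apply the mirror image of Lemma \ref{lem:oneside} to $B^0$ and $B^1$. For almost every $m\in\Gamma^*$, it gives $l\ge1$ and a rational $\zeta>0$ such that
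$$e^\beta\mu(B^1R\mid\cG_{<l})(m)-\mu(B^0R\mid\cG_{<l})(m)\ge\zeta\,\mu(R\mid\cG_{<l})(m)\qquad\text{for all }R\in\F_{\ge l}.$$
For fixed $l$ and $\zeta$, this condition on $m$ defines an event $H^*\in\cG_{<l}$. Choose $l$, $\zeta$ and an $M$-word $u$ on $[0,l)$ such that $\Gamma^*H^*u$ has positive measure. Then $Z'=Z\cap u$ has positive measure, and $H^*w_0u=Hw_0u$ for some left event $H$ of $w_0$ with $\mu(Hw_0)>0$. Integrating over $Hw_0u$ and using Lemma \ref{lem:basic}(1), we obtain
$$e^\beta\mu(HB^1uR)-\mu(HB^0uR)\ge\zeta\mu(Hw_0uR)\ge\zeta'\mu(w_0uR)\qquad(R\in\F_{\ge l}),$$
where $\zeta'=\zeta K^{-1}\mu(H\mid w_0)>0$.

Translate this by $t\le-l$ and disintegrate over $M_{[0,\infty)}$. For almost every $z$, we get
$$e^\beta\mu^z((HB^1)_tvS)-\mu^z((HB^0)_tvS)\ge\zeta'\mu^z((w_0)_tvS)$$
for all $t\le-l$, all $M$-words $v$ on $[t,0)$ that begin with $u$, and all $S\in\F_{\ge0}$.

Now take a typical $m$ and $n\ge\max(n_0,3l)$ in Lemma \ref{lem:nest}, and let $w=m_{[-n,0)}$. For $t\in T_n$ and $v=m_{[t,0)}$, the right side above is at least $\zeta'\mu^z(wS)$. Thus \eqref{eq:stable} holds whenever $\mu^z(wR)$ and $\mu^z(wR')$ are positive. If one of them vanishes, then \eqref{eq:D} is trivial. Hence $D(w)\le2\eta$.
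\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:screen}]
By Lemma \ref{lem:D}, its mirror image and ergodicity, some word $W$ of positive measure contains $w_0$, a word $w_1$ with $D(w_1)\le\ep/6$, and a word with the mirrored property. Let $w$ be a word of positive measure on $\hat I=[-n,0)$ that contains $W$ on each side of $I$. Under $\mu(\cdot\mid w)$, let $p_-$, $p_+$ and $p$ be the conditional laws of $X_I$ given $\F_{<-n}$, given $\F_{\ge0}$, and given both.

Let $a,a'$ be $X$-words on $I$, and let $L$ and $R$ be left and right events of $w$. Applying (G1) to a copy of $w_1$ on the left of $I$ gives
$$\mu^z(LwaR)\,\mu^z(wa'R)\le e^{\ep/6}\mu^z(Lwa'R)\,\mu^z(waR).$$
Take a typical point $x\in w$, put $z=\pi(x)^+$, and let $L$ and $R$ shrink through cylinders containing $x$. Martingale convergence gives $\Theta(p,p_+)\le\ep/6$ almost surely. By symmetry, $\Theta(p,p_-)\le\ep/6$, and so $\Theta(p_-,p_+)\le\ep/3$ almost surely.

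By Lemma \ref{lem:basic}(1), the joint law of $X_{(-\infty,-n)}$ and $X_{[0,\infty)}$ under $\mu(\cdot\mid w)$ is equivalent to the product of its marginals. By Fubini's theorem, some fixed value $q$ of $p_-$ therefore satisfies $\Theta(q,p_+)\le\ep/3$ almost surely. Hence $\Theta(q,p)\le\ep/2$ almost surely. Both laws in the definition of screening are averages of $p$, so both lie within $\ep/2$ of $q$.
\end{proof}

\subsection{A relative isomorphism theorem}

\begin{thm}\label{thm:relative}
Let $X$ and $Y$ be ergodic extensions of the same non-atomic process $M$, with $h(X)=h(Y)>h(M)$. Suppose that both have $\ep$-screening words for every $\ep>0$. Then $X$ and $Y$ are finitarily isomorphic.
\end{thm}

The proof follows the plan of Keane and Smorodinsky \cite{KS1}: partial codes on nested blocks are refined, alternately in the two directions, by a marriage lemma. As in \cite{dJ}, we work with couplings. Our blocks are not independent, and their conditional laws are known only approximately. We therefore need partial codes that tolerate perturbations of both marginals.

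\begin{defn}
Let $P$ and $Q$ be probability vectors on finite sets. A relation $\cR$ between these sets is \textit{$\delta$-robust} for $(P,Q)$ if all $P',Q'$ with $\Theta(P',P)\le\delta$ and $\Theta(Q',Q)\le\delta$ have a coupling carried by $\cR$.
\end{defn}

In the following marriage lemma, it is essential that $\delta'$ does not depend on the sizes of the sets.

\begin{lem}\label{lem:marriage}
For $\delta,\eta\in(0,1)$ there is $\delta'=\delta'(\delta,\eta)\in(0,\delta)$ with the following property. Let $P$ and $Q$ be probability vectors on finite sets, and let $\bar P$ and $\bar Q$ be their images under maps $a\mapsto\bar a$ and $b\mapsto\bar b$. Let $\theta>0$ and $0<s_-\le s_+$. Assume that
\begin{enumerate}
\item $\bar\cR$ is a $\delta$-robust relation for $(\bar P,\bar Q)$;
\item $P(a)\le\theta\bar P(\bar a)$ and $Q(b)\le\theta\bar Q(\bar b)$ for all $a,b$;
\item for each of $P$ and $Q$, the points with mass in $[s_-,s_+]$ have total mass at least $1-\eta$.
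\end{enumerate}
Then there are a set $\cD$ with $P(\cD)\ge1-3\eta-2\theta s_+/s_-$ and a map $f$ on $\cD$ such that
$$\cR=\{(a,b):\ (\bar a,\bar b)\in\bar\cR,\text{ and }\bar b=f(a)\text{ if }a\in\cD\}$$
is $\delta'$-robust for $(P,Q)$.
\end{lem}
\begin{proof}
Choose a coupling $\lambda$ of $\bar P$ and $\bar Q$, carried by $\bar\cR$, with minimal support. As a bipartite graph, the support is a forest, since otherwise we could remove an edge by alternately adding and subtracting mass around a cycle. Call $a$ or $b$ \textit{typical} if its mass lies in $[s_-,s_+]$, and call a vertex typical if it is the image of a typical point. By (2), each side has at most $\theta/s_-$ typical vertices. So at most $2\theta/s_-$ edges join two typical vertices.

Regard each edge $(u,v)$ as a bin of capacity $(1-\eta)\lambda(u,v)$. Go through the typical points $a$ one at a time. If some bin $(\bar a,v)$ still has room for the mass $P(a)$, put $a$ into one such bin and set $f(a)=v$. Otherwise reject $a$. Let $\cD$ be the set of points placed in bins, and let $\lambda_1(u,v)$ be the final mass in the bin $(u,v)$.

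If a typical point over $u$ was rejected, then $u$ is typical and every bin at $u$ has less than $s_+$ of room left. The mass over $u$ outside $\cD$ is then at most
$$\eta\bar P(u)+\sum_v\min\{\lambda(u,v),s_+\}.$$
Summing over such $u$, and separating atypical from typical $v$, gives at most $2\eta+2\theta s_+/s_-$. Over every other $u$, only atypical points lie outside $\cD$, and their total mass is at most $\eta$. This proves the bound on $P(\cD)$.

Choose $\delta'<\delta$ so that $\kappa=e^{\delta'}-1$ satisfies $2\kappa<\eta$ and $(\eta+2\kappa)/(\eta-2\kappa)\le e^\delta$. Let $P',Q'$ be within $\delta'$ of $P,Q$, with images $\bar P',\bar Q'$. Define
$$\lambda_1'(u,v)=P'\{a\in\cD:\bar a=u,\ f(a)=v\},\qquad\lambda_2=(1-\eta)\lambda-\lambda_1\ge0.$$
Then $|\lambda_1'+\lambda_2-(1-\eta)\lambda|\le\kappa\lambda$. Subtract the marginals of $\lambda_1'+\lambda_2$ from $\bar P'$ and $\bar Q'$. The first remainder lies between $(\eta-2\kappa)\bar P$ and $(\eta+2\kappa)\bar P$, the second satisfies the same bounds with $\bar Q$, and their total masses agree. After normalization they are within $\delta$ of $\bar P$ and $\bar Q$. By (1), they are the marginals of a measure $\lambda_3$ on $\bar\cR$.

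The first marginal of $\lambda_2+\lambda_3$ is $u\mapsto P'\{a\notin\cD:\bar a=u\}$. Sample $a$ from $P'$. If $a\in\cD$, set $v=f(a)$. Otherwise sample $v$ with probability proportional to $(\lambda_2+\lambda_3)(\bar a,v)$. Then $(\bar a,v)$ has law $\lambda'_1+\lambda_2+\lambda_3$, so $v$ has law $\bar Q'$. Finally, sample $b$ from $Q'(\cdot\mid\bar b=v)$. This couples $P'$ and $Q'$ on $\cR$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:relative}]
Let $\mu,\nu,\rho$ be the laws of $X,Y,M$, and put $h=h(X)-h(M)$. Since $M$ is ergodic, any two words of positive measure are contained in a third. So screening words can be chosen to serve for both extensions.

\medskip\noindent\textbf{Step 1: A source of randomness.}
We find an $M$-word $W_*$ of positive measure and $\gamma\in(0,1)$ such that, if $W_*$ is placed on an interval $S$, then
\begin{equation}\label{eq:random}
\mu(aW_*G)\le\gamma\,\mu(W_*G)\qquad\text{for all $X$-words $a$ on $S$ and all }G\in\F_{\Z\setminus S},
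\end{equation}
and likewise for $Y$. Since $h>0$, the symbol $X_0$ is not a function of $M$. Hence there is a word $w$ of positive measure, containing a $1$-screening word on each side of $0$, such that $\mu(X_0\in\cdot\mid w)$ is not a point mass. Let $1-p$ be the largest atom of this law. By screening, every atom is at most $1-p/e$ after further conditioning on any event outside the interval of $w$. Take $W_*$ to contain $w$ and the corresponding word for $Y$.

\medskip\noindent\textbf{Step 2: Cells and cores.}
Fix a point $m^*$ in the support of $\rho$ that has $W_*$ on $[0,|W_*|)$, and in which every word of positive measure occurs infinitely often in both directions. We will choose radii $|W_*|=r_0<r_1<\cdots$. Put
$$O_j=\{m:m_{[-r_j,r_j]}=m^*_{[-r_j,r_j]}\},\qquad C_j(m)=\{t:\s^tm\in O_j\}.$$
The sets $C_j(m)$ decrease with $j$, and almost surely each is unbounded in both directions. A \textit{$j$-cell} is an interval $[t,t')$ between consecutive points of $C_j(m)$. Its \textit{type} is the word $m_{[t-r_j,t'+r_j]}$, up to translation. The type determines the positions and types of the cells of lower level inside it. All choices attached to a cell will depend only on its level and type, and we ignore types of measure zero.

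Set $\delta_0=1$. At stage $j\ge1$, we make the following choices in order.
\begin{itemize}
\item Put $\eta_j=2^{-j}$ and $\delta_j=\delta'(\delta_{j-1}/2,\eta_j)$.
\item Choose a $(\delta_j/2)$-screening word $W_j$.
\item Choose $u_j,v_j\ge|W_*|$ such that $u_j,-v_j\in C_{j-1}(m^*)$, and such that $W_j$ occurs in both $m^*_{[0,u_j)}$ and $m^*_{[-v_j,0)}$.
\item Choose $r_j\ge u_j+v_j+r_{j-1}$, as large as Step 4 requires.
\end{itemize}
If a $j$-cell $\hat J=[t,t')$ has length greater than $u_j+v_j$, its \textit{core} is $J=[t+u_j,t'-v_j)$. Other cells, including all $0$-cells, have no core. A $j$-core $J$ is a union of $(j-1)$-cells, and $m_{\hat J}$ contains $W_j$ on each side of $J$. In particular, any two cores are nested or disjoint. Define
$$P_J=\mu(X_J\in\cdot\mid m_{\hat J}),\qquad Q_J=\nu(Y_J\in\cdot\mid m_{\hat J}).$$
Screening and martingale convergence give, for almost every $m$,
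\begin{equation}\label{eq:fiber}
\Theta(\mu_m(X_J\in\cdot),P_J)\le\delta_j/2,\qquad\Theta(\nu_m(Y_J\in\cdot),Q_J)\le\delta_j/2.
\end{equation}

We will construct inductively, for every $j$-core $J$, a relation $\cR_J$ between $X$-words and $Y$-words on $J$ such that
\begin{itemize}
\item[(R1)] $\cR_J$ is $\delta_j$-robust for $(P_J,Q_J)$;
\item[(R2)] if $(a,b)\in\cR_J$, then $(a_I,b_I)\in\cR_I$ for every core $I\subset J$.
\end{itemize}

\medskip\noindent\textbf{Step 3: The inherited relation.}
Assume that the relations of level less than $j$ have been constructed, and let $J$ be a $j$-core. List the maximal cores of lower level inside $J$ as $I_1,\dots,I_e$, in order of non-increasing level. Let $\bar J$ be their union, which may be empty. Write $\bar a,\bar b$ for the restrictions of words to $\bar J$, and $\bar P_J,\bar Q_J$ for the corresponding marginals. We claim that
$$\bar\cR_J=\{(\bar a,\bar b):(a_{I_l},b_{I_l})\in\cR_{I_l}\text{ for all }l\}$$
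is $(\delta_{j-1}/2)$-robust for $(\bar P_J,\bar Q_J)$.

Let $I_l$ have level $i$. Its cell $\hat I_l$ lies in $J$ and is disjoint from $I_1,\dots,I_{l-1}$. Indeed, an earlier core of level $i$ lies in a different $i$-cell. An earlier core of higher level is a union of $i$-cells, and by maximality it does not contain $\hat I_l$. By screening, the law of the word on $I_l$ under $\bar P_J$, given the words on $I_1,\dots,I_{l-1}$, is therefore within $\delta_i/2$ of $P_{I_l}$. If $\Theta(P',\bar P_J)\le\delta_{j-1}/2$, then the corresponding conditional law under $P'$ is within $\delta_{j-1}/2+\delta_i/2\le\delta_i$ of $P_{I_l}$. The same holds for any $Q'$ within $\delta_{j-1}/2$ of $\bar Q_J$.

By (R1), whatever pairs of words have been sampled on $I_1,\dots,I_{l-1}$, the two conditional laws on $I_l$ can be coupled on $\cR_{I_l}$. Doing so for $l=1,\dots,e$ couples $P'$ and $Q'$ on $\bar\cR_J$. This proves the claim.

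\medskip\noindent\textbf{Step 4: Refinement.}
For $t\in C_{j-1}(m)$, the interval $[t,t+|W_*|)$ carries $W_*$. It meets no core of level $i<j$, because $t\in C_i(m)$ and $u_i\ge|W_*|$. Let $N(J)$ be the largest number of disjoint intervals of this form inside $J$. Condition on $m_{\hat J}$ and on the word on $\bar J$, and reveal these intervals one at a time. By \eqref{eq:random},
$$P_J(a)\le\theta\bar P_J(\bar a),\qquad Q_J(b)\le\theta\bar Q_J(\bar b),\qquad\text{where }\theta=\gamma^{N(J)}.$$

Let $r_j\to\infty$, keeping all earlier choices fixed. Since $\rho$ is non-atomic, the $j$-cell $\hat J$ containing $0$ increases to $\Z$ almost surely. So does its core $J$, which omits only $u_j+v_j$ sites. The ergodic theorem gives $\liminf N(J)/|J|\ge\rho(O_{j-1})/|W_*|$. Hence there is a constant $\tau>0$, independent of $r_j$, such that almost surely $\theta\le e^{-3\tau|J|}$ for large $r_j$. Put
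$$s_-=e^{-(h+\tau)|J|},\qquad s_+=e^{-(h-\tau)|J|}.$$
Then $\theta s_+/s_-\to0$ almost surely.

For $m=\pi(x)$, we have $\mu(x_{\hat J})\le P_J(x_J)\rho(m_{\hat J})\le\mu(x_J)$. Lemma \ref{lem:SMB}, applied to $X$ and $M$, shows that almost surely $P_J(x_J)\in[s_-,s_+]$ for large $r_j$. So for almost every $m$, the $\mu_m$-probability that $P_J(X_J)\notin[s_-,s_+]$ tends to $0$. By \eqref{eq:fiber}, so does its $P_J$-probability. The same holds for $Q_J$.

Call a $j$-core \textit{regular} if $2\theta s_+/s_-\le\eta_j$ and $(P_J,Q_J)$ satisfies hypothesis (3) of Lemma \ref{lem:marriage} with $\eta=\eta_j$. This depends only on the type. By the preceding paragraphs, we can fix $r_j$ so that
\begin{equation}\label{eq:regular}
\rho\{m:0\text{ lies in a regular $j$-core}\}\ge1-\eta_j.
\end{equation}

If $J$ is regular and $j$ is odd, apply Lemma \ref{lem:marriage} to $\bar\cR_J$. We obtain a relation $\cR_J$, a set $\cD_J$ of $X$-words with $P_J(\cD_J)\ge1-4\eta_j$, and a map $f_J$ such that
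\begin{equation}\label{eq:code}
(a,b)\in\cR_J\text{ and }a\in\cD_J\quad\Longrightarrow\quad b_{\bar J}=f_J(a).
\end{equation}
If $J$ is regular and $j$ is even, do the same with $X$ and $Y$ exchanged. If $J$ is not regular, put $\cD_J=\emptyset$ and $\cR_J=\{(a,b):(\bar a,\bar b)\in\bar\cR_J\}$. This relation is $\delta_j$-robust by Step 3. In every case (R1) and (R2) hold, which completes the induction.

\medskip\noindent\textbf{Step 5: The isomorphism.}
By \eqref{eq:regular} and the Borel--Cantelli lemma, almost surely $0$ lies in a regular $j$-core $J_j$ for all large $j$. For large $j$ we then have $\hat J_{j-1}\subset J_j$ and $J_{j-1}\subset\bar J_j$. So $0\in\bar J_j$, and $J_j$ increases to $\Z$. By \eqref{eq:fiber}, for odd $j$ the probability that $0$ lies in a regular $j$-core $J$ with $X_J\notin\cD_J$ is at most $4e^{\delta_j/2}\eta_j$. A second application of the Borel--Cantelli lemma shows that, almost surely, $x_{J_j}\in\cD_{J_j}$ for all large odd $j$.

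For $t\in\Z$, take the least odd $j$ for which some $j$-core $J$ has $t\in\bar J$ and $x_J\in\cD_J$, and define $\chi(x)_t=f_J(x_J)_t$. By stationarity, $\chi$ is defined $\mu$-almost everywhere. It commutes with the shift, and the computation of $\chi(x)_t$ inspects only finitely many coordinates of $x$. Define $\chi'(y)$ for $\nu$-almost every $y$ in the same way, using the even levels.

It remains to show that these maps preserve the measures and are inverse to each other. Fix a typical $m$. By (R1) and \eqref{eq:fiber}, for each large $j$ there is a coupling of $\mu_m$ and $\nu_m$ carried by the closed set $\{(x,y):(x_{J_j},y_{J_j})\in\cR_{J_j}\}$. These sets decrease by (R2). A weak$^*$ limit point $\lambda_m$ of the couplings is therefore a coupling of $\mu_m$ and $\nu_m$ under which $(x_I,y_I)\in\cR_I$ for every core $I$. By \eqref{eq:code} and its counterpart at even levels,
$$y=\chi(x)\quad\text{and}\quad x=\chi'(y)\qquad\text{for $\lambda_m$-almost every }(x,y).$$
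Thus, for almost every $m$, we have $\chi_*\mu_m=\nu_m$, with $\chi'\circ\chi=\mathrm{id}$ $\mu_m$-almost everywhere and $\chi\circ\chi'=\mathrm{id}$ $\nu_m$-almost everywhere. Integrating these statements over $m$ shows that $\chi$ is a finitary isomorphism.
\end{proof}

\subsection{From the relative theorem to Bernoulli shifts}
As in \cite{KS1,KS2}, we pass through an intermediate process that shares one factor with the given process and another with a Bernoulli shift.

\begin{thm}\label{thm:key}
A process with bounded dependence is $\psi$-mixing, and it is finitarily isomorphic to every Bernoulli shift of the same entropy.
\end{thm}
\begin{proof}
Let $X$ satisfy \eqref{eq:bd}. The lower bound, applied to a tail event and its complement, shows that $X$ has the $K$-property. The first assertion is Bradley's theorem \cite{Br2}. It is also the case of Lemma \ref{lem:D} in which $M$ has a single symbol and $w_0$ has length $g$. For the second assertion, we may assume that $\mu$ is not a point mass. Then $\mu$ is non-atomic and $h(X)>0$.

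A word is \textit{unbordered} if two distinct occurrences of it never overlap. Lyndon words are unbordered, and every word is a lexicographically non-increasing concatenation of Lyndon words \cite[Chapter 5]{Lothaire}. If only $d<\infty$ Lyndon words had positive measure, there would be at most $(n+1)^d$ words of length $n$ and positive measure, contradicting $h(X)>0$. So there are arbitrarily long unbordered words of positive measure. Since $\mu$ is non-atomic, their measures tend to $0$.

Fix such a word $\sI$, of length $\ell>g$, for which the partition $\{[\sI],[\sI]^c\}$ has entropy less than $h(X)$. Let $M_t$ be the indicator of $[\sI]_t$. Then $M$ is a nontrivial factor of $X$, so it is non-atomic and $0<h(M)<h(X)$. The process $(X,M)$ is an extension of $M$, and it is isomorphic to $X$ by block codes.

Let $w_0=10^{\ell+g-1}1$, placed on $[0,\ell+g]$. Since $\sI$ is unbordered and $g<\ell$, the event $w_0$ equals $[\sI]\cap[\sI]_{\ell+g}$. For the process $(X,M)$, a left event $L$ of $w_0$ depends only on $X_{(-\infty,\ell)}$, and a right event $R$ depends only on $X_{[\ell+g,\infty)}$. By \eqref{eq:bd}, $\mu(Lw_0R)$ is within a factor $K$ of $\mu(L\cap[\sI])\,\mu([\sI]_{\ell+g}\cap R)$. Hence $w_0$ is a junction, and Proposition \ref{prop:screen} provides screening words.

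Let $U$ be an i.i.d.\ process, independent of $M$, with entropy $h(X)-h(M)$. The process $(M,U)$ is an ergodic extension of $M$ for which every word of positive measure is $0$-screening. By Theorem \ref{thm:relative}, $X$ is finitarily isomorphic to $(M,U)$.

Now regard $(M,U)$ as an extension of the non-atomic process $U$. The process $M$ satisfies \eqref{eq:bd} with gap $g+\ell$, and by Fubini's theorem so does $(M,U)$. A $U$-word of length $g+\ell$ and positive measure is independent of all coordinates of $(M,U)$ outside its interval. It is therefore a junction, and Proposition \ref{prop:screen} applies again. Let $U'$ be an i.i.d.\ process, independent of $U$, with entropy $h(M)>0$. By Theorem \ref{thm:relative} over the base $U$, the process $(M,U)$ is finitarily isomorphic to the Bernoulli shift $(U',U)$. Proposition \ref{prop:KS} completes the proof.
\end{proof}

\section{Proof of main theorems}\label{sec:main}

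\subsection{Proof of Theorem \ref{thm:A}}
We first express the hypotheses on $\Phi$ in terms of its equilibrium state. The upper bound below also appears in \cite{CP1,CP2}.

\begin{lem}\label{lem:UL}
The measure $\mu$ of Proposition \ref{prop:gibbs} satisfies \eqref{eq:UL}, with $k$ as in \eqref{eq:qm}.
\end{lem}
\begin{proof}
Subadditivity gives $\wt\Phi(\sI\sJ)\le\wt\Phi(\sI)\wt\Phi(\sJ)$ when $\sI\sJ\in\cL$. Hence $\mu([\sI\sJ])\le C_0^3\mu([\sI])\mu([\sJ])$. If $\sK$ is as in \eqref{eq:qm}, then
$$\mu([\sI\sK\sJ])\ge c\,C_0^{-3}e^{-k|P(\Phi)|}\mu([\sI])\mu([\sJ]).$$
This proves \eqref{eq:UL} for cylinders, and therefore for all events.
\end{proof}

Assume that $\mu$ is totally ergodic. By Lemmas \ref{lem:UL} and \ref{lem:period}, or by \cite[Theorem A]{CP1}, it is mixing. By Proposition \ref{prop:gap}, it has bounded dependence. Theorem \ref{thm:key} now gives (2) and (3).

For (1), let $q$ be the size of the alphabet, and let $\sI,\sJ\in\cL$. By \eqref{eq:bd}, some word $\sK$ of length $g$ satisfies $\mu([\sI\sK\sJ])\ge q^{-g}K^{-1}\mu([\sI])\mu([\sJ])>0$. Then $\sI\sK\sJ\in\cL$, and Proposition \ref{prop:gibbs} gives
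$$\wt\Phi(\sI\sK\sJ)\ge q^{-g}K^{-1}C_0^{-3}e^{gP(\Phi)}\,\wt\Phi(\sI)\wt\Phi(\sJ).$$
This proves the theorem. \qed

\medskip
Conversely, if (1) holds, then the proof of Lemma \ref{lem:UL} gives bounded dependence, and hence total ergodicity. Each of (2) and (3) also implies total ergodicity.

\subsection{Proof of Theorem \ref{thm:B}}
A $\psi$-mixing process has bounded dependence, so Theorem \ref{thm:key} applies. \qed

\subsection{Proof of Theorem \ref{thm:C}}
Lemmas \ref{lem:UL} and \ref{lem:period} give the decomposition into $p\le k+1$ measures. As a process of blocks of length $p$, each of them is mixing and satisfies \eqref{eq:UL}. Apply Proposition \ref{prop:gap} and Theorem \ref{thm:key}. \qed

\subsection{Proof of Theorem \ref{thm:D}}
The $\psi$-mixing property can be tested on cylinders, so it passes to natural extensions. Part (1) thus follows from Proposition \ref{prop:morris} and Theorem \ref{thm:B}. Part (2) follows from Proposition \ref{prop:typical} and Theorem \ref{thm:A}. \qed

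\begin{thebibliography}{CFH08}

\bibitem[Aus26]{Austin} T. Austin, \emph{Bernoullicity of unique equilibrium measures and differentiability of the pressure}, arXiv:2611.37709.

\bibitem[Bow75]{Bowen} R. Bowen, \emph{Equilibrium states and the ergodic theory of Anosov diffeomorphisms}, Lecture Notes in Math. 470, Springer, 1975.

\bibitem[Bra80]{Br1} R. C. Bradley, \emph{On the strong mixing and weak Bernoulli conditions}, Z. Wahrsch. Verw. Gebiete \textbf{51} (1980), 49--54.

\bibitem[Bra83]{Br2} R. C. Bradley, \emph{On the $\psi$-mixing condition for stationary random sequences}, Trans. Amer. Math. Soc. \textbf{276} (1983), 55--66.

\bibitem[CP20]{CP1} B. Call and K. Park, \emph{The $K$-property for subadditive equilibrium states}, arXiv:2004.13087.

\bibitem[CP21]{CP2} B. Call and K. Park, \emph{Bernoulli property of subadditive equilibrium states}, arXiv:2109.10721.

\bibitem[CFH08]{CFH} Y.-L. Cao, D.-J. Feng, and W. Huang, \emph{The thermodynamic formalism for sub-additive potentials}, Discrete Contin. Dyn. Syst. \textbf{20} (2008), 639--657.

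\bibitem[CFS82]{CFS} I. P. Cornfeld, S. V. Fomin, and Ya. G. Sinai, \emph{Ergodic theory}, Springer, 1982.

\bibitem[dJ81]{dJ} A. del Junco, \emph{Finitary codes between one-sided Bernoulli shifts}, Ergodic Theory Dynam. Systems \textbf{1} (1981), 285--301.

\bibitem[dJR79]{dJR} A. del Junco and M. Rahe, \emph{Finitary codings and weak Bernoulli partitions}, Proc. Amer. Math. Soc. \textbf{75} (1979), 259--264.

\bibitem[Fen11]{Feng} D.-J. Feng, \emph{Equilibrium states for factor maps between subshifts}, Adv. Math. \textbf{226} (2011), 2470--2502.

\bibitem[KS79a]{KS1} M. Keane and M. Smorodinsky, \emph{Bernoulli schemes of the same entropy are finitarily isomorphic}, Ann. of Math. \textbf{109} (1979), 397--406.

\bibitem[KS79b]{KS2} M. Keane and M. Smorodinsky, \emph{Finitary isomorphisms of irreducible Markov shifts}, Israel J. Math. \textbf{34} (1979), 281--286.

\bibitem[Lot83]{Lothaire} M. Lothaire, \emph{Combinatorics on words}, Addison-Wesley, 1983.

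\bibitem[MS22]{MS} T. Meyerovitch and Y. Spinka, \emph{Entropy-efficient finitary codings}, arXiv:2201.06542.

\bibitem[MP22]{MP} R. Mohammadpour and K. Park, \emph{Uniform quasi-multiplicativity of locally constant cocycles and applications}, arXiv:2209.08999.

\bibitem[MV25]{MV} R. Mohammadpour and P. Varandas, \emph{Statistical properties of equilibrium states for fiber-bunched matrix cocycles and applications}, arXiv:2508.05771.

\bibitem[Mor20]{Morris} I. D. Morris, \emph{Totally ergodic generalised matrix equilibrium states have the Bernoulli property}, arXiv:2011.11497.

\bibitem[Par19]{Park} K. Park, \emph{Quasi-multiplicativity of typical cocycles}, arXiv:1903.03928.

\bibitem[Pir20]{Piraino} M. Piraino, \emph{The weak Bernoulli property for matrix Gibbs states}, Ergodic Theory Dynam. Systems \textbf{40} (2020), 2219--2238.

\bibitem[Rud81]{Rud1} D. J. Rudolph, \emph{A characterization of those processes finitarily isomorphic to a Bernoulli shift}, Ergodic theory and dynamical systems I, Progr. Math. 10, Birkh\"auser, 1981, 1--64.

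\bibitem[Rud82]{Rud2} D. J. Rudolph, \emph{A mixing Markov chain with exponentially decaying return times is finitarily Bernoulli}, Ergodic Theory Dynam. Systems \textbf{2} (1982), 85--97.

\bibitem[Smo92]{Smor} M. Smorodinsky, \emph{Finitary isomorphism of $m$-dependent processes}, Symbolic dynamics and its applications, Contemp. Math. 135, Amer. Math. Soc., 1992, 373--376.

\bibitem[Spi25]{Spinka} Y. Spinka, \emph{A new proof of finitary isomorphism for Markov chains}, arXiv:2506.04069.

\end{thebibliography}
\end{document}
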